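\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\title{Asymptotic geometry of metabelian groups\\ of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finitely generated groups $\Gamma$ with an abelian torsion normal subgroup $A$ and a free abelian quotient $Q$. These can be seen as lamplighters over $Q$ whose lamps satisfy arbitrary linear relations. We show that every self-quasi-isometry of $\Gamma$ preserves, with a power-saving error, the part of the projection to $Q$ detected by the components of $A$ of Krull dimension at least two. When these components detect all of $Q$, we deduce that every finitely generated group quasi-isometric to $\Gamma$ is (locally finite)-by-(virtually metabelian), hence elementary amenable. The extension need not split, and $A$ may have non-reduced and embedded components of different dimensions. The main tool is a counting argument, which locates a point of $\Gamma$ by means of a large family of nearby lamp configurations.
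\end{abstract}

\tableofcontents

\section{Introduction}

A Cayley graph can remember a great deal of algebra. The model statement is Gromov's theorem \cite{Gro}, by which a group quasi-isometric to a nilpotent group is virtually nilpotent. The literal analogue for solvable groups is false: Dyubina \cite{Dyu} noticed that the Cayley graph of a wreath product $F\wr H$ with finite lamps depends on $F$ only through its order. The groups so obtained are still \emph{elementary amenable}, i.e.\ built from finite and abelian groups by extensions and directed unions. This leaves the following question.

\begin{question}\label{q:main}
Let $\Gamma$ be a finitely generated solvable group, for instance a metabelian group. Is every finitely generated group quasi-isometric to $\Gamma$ elementary amenable?
\end{question}

The answer is positive for finitely presented non-polycyclic abelian-by-cyclic groups, by Farb and Mosher \cite{FM}, and for $F\wr\Z$, by Eskin, Fisher and Whyte \cite{EFW}. For polycyclic groups it follows from a recent theorem of OpenAI \cite{OAI}, which extends \cite{EFW,Pen}.

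Over higher-dimensional bases, Genevois and Tessera \cite{GT} proved that quasi-isometries between lamplighters over one-ended finitely presented groups respect the projection to the base. They classified these lamplighters, and asked which groups are quasi-isometric to $\Z_n\wr\Z^m$. Their method and its extensions \cite{GT2,BGT,Dum} use the failure of simple connectivity caused by far-apart lamps. It does not apply to general metabelian groups, where relations between the lamps may even make the group finitely presented. In this article we allow arbitrary relations.

\begin{definition}\label{def:main}
A \emph{metabelian group of positive characteristic} is a finitely generated group $\Gamma$ with an exact sequence
$$1\to A\to\Gamma\xrightarrow{\ \pi\ }Q\to1,$$
where $A$ is an abelian torsion group and $Q\cong\Z^d$. Let $A^{\le1}$ be the largest $\Z[Q]$-submodule of $A$ of Krull dimension at most one, and let $Z\le Q$ consist of the elements that act on $A/A^{\le1}$ with finite order. We say that $\Gamma$ is \emph{thick} if $Z=0$.
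\end{definition}

Every finitely generated metabelian group with torsion commutator subgroup has a finite-index subgroup of this form. Our main result answers Question~\ref{q:main} for all thick groups.

\begin{thm}\label{thm:rigid}
Let $\Gamma$ be a thick metabelian group of positive characteristic. Every finitely generated group quasi-isometric to $\Gamma$ has a locally finite normal subgroup with virtually metabelian quotient. In particular, it is elementary amenable.
\end{thm}

The locally finite subgroup cannot be omitted, as $\mathfrak A_5\wr\Z^2$ and $\Z_{60}\wr\Z^2$ show.

\begin{cor}\label{cor:ex}
The conclusion of Theorem~\ref{thm:rigid} holds for groups quasi-isometric to any of the following:
\begin{itemize}
\item[(i)] a finite direct product of lamplighters $F_j\wr\Z^{d_j}$, with $F_j$ finite non-trivial and $d_j\ge2$;
\item[(ii)] a non-abelian finitely generated subgroup of $K\rtimes K^\times$, where $K$ is a field of positive characteristic, whose linear parts generate a subfield of transcendence degree at least two;
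\item[(iii)] a metabelian group of positive characteristic such that $Q$ acts faithfully on $A$ and no irreducible component of the support of $A$ is a curve.
\end{itemize}
\end{cor}

Item (i) gives structural information on the groups asked about in \cite{GT}. Item (ii) includes finitely presented groups, such as the Baumslag-type group
$$\F_p[x^{\pm1},y^{\pm1},(1+x)^{-1},(1+y)^{-1}]\rtimes\Z^4.$$

\paragraph{A height theorem.} The geometric statement behind Theorem~\ref{thm:rigid} needs no thickness assumption. Fix a Euclidean norm $|\cdot|$ on $Q\otimes\R$. For $W\le Q$, let $|q|_W$ denote the distance from $q$ to $W\otimes\R$.

\begin{thm}\label{thm:height}
Let $\Gamma$ be a metabelian group of positive characteristic and set $c=1/(2d+5)$. For every $\lambda\ge1$ there is a constant $C$ with the following property. If $f:\Gamma\to\Gamma$ is a $(\lambda,\lambda)$-quasi-isometry, $R\ge1$, and $x,y$ are joined by a path whose projection to $Q$ has diameter at most $R$, then
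$$|\pi f(x)-\pi f(y)|_Z\le C\left(|\pi(x)-\pi(y)|_Z+R^{1-c}\right).$$
\end{thm}

The error is sublinear in the diameter of the projection, which may be much smaller than the length of the path. This is why it suffices for Theorem~\ref{thm:rigid}. For $\Z_n\wr\Z^m$ itself, \cite{GT} gives a bounded error.

We do not settle Question~\ref{q:main} for all metabelian groups. Characteristic zero is not treated, and Theorem~\ref{thm:rigid} excludes directions of $Q$ that are central or detected only by curves, as in $F\wr\Z$.

\paragraph{Clouds of lamps.} A component of $A$ of dimension $k$ has about $e^{\rho^k}$ configurations supported in a region of size $\rho$, whereas a ball of radius $L$ in $\Gamma$ has $e^{O(L)}$ elements. If $k\ge2$ and $L\ll\rho^k$, a path of length $L$ therefore cannot carry this ``cloud'' of configurations elsewhere. Section~\ref{s:clouds} turns this remark into an estimate for the components of largest dimension. Section~\ref{s:height} shows that a cloud also survives long modifications performed away from it, and reaches the other components by induction, using thinner and thinner regions.

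Several ingredients come from earlier work. Comparing two distant modifications made in either order is the idea behind the circles of leaves in \cite{GT}. The end of the proof of Lemma~\ref{lem:expand} is Erschler's argument for F{\o}lner functions \cite{Ers}. Volume comparisons, and the passage from heights to algebra, are central in \cite{EFW,OAI}. Section~\ref{s:rigid} follows Shalom's use of reduced cohomology \cite{Sha} and uses an estimate of Ozawa \cite{Oza}; see also \cite{EO}.

\section{Preliminaries}

We keep the notation of Definition~\ref{def:main}. Since $Q$ is finitely presented, $A$ is a finitely generated $\Z[Q]$-module. In particular it has finite exponent.

\paragraph{2.1. Cells.} We write $A$ and $Q$ additively, and $q\cdot u$ for the action. Word metrics are left-invariant. If $\pi(x)=\pi(y)$, we denote by $y-x$ the element $u\in A$ such that $y=ux$. For $g\in\Gamma$ and $u,v\in A$, we have
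\begin{equation}\label{eq:basic}
yg-xg=y-x\qquad\text{and}\qquad d(vx,uvx)=d(x,ux).
\end{equation}

Given a basis of $Q$, lift it to $t_1,\dots,t_d\in\Gamma$. Choose a finite subgroup $A_0\le A$ that generates $A$ as a module and contains the commutators of the $t_a^{\pm1}$. We use the generating set $A_0\cup\{t_a^{\pm1}\}$, and call a path \emph{horizontal} if it only uses the $t_a^{\pm1}$. We shall change the basis finitely many times, which only affects constants.

For $F\subset Q$, set $A_F=\sum_{q\in F}q\cdot A_0$. A \emph{box} is a product of finite intervals in our coordinates. A \emph{cell} over a box $F$ is a connected component of $\pi^{-1}(F)$.

\begin{fact}\label{fact:cell}
Let $\pi(x)=\pi(y)$. If $F$ is a box containing $\pi(x)$, then $x,y$ lie in the same cell over $F$ if and only if $y-x\in A_F$. If $x,y$ are joined by a path projecting into a convex set, then $y-x\in A_{F'}$, where $F'$ is the $O(1)$-neighbourhood of that set.
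\end{fact}

\begin{proof}
Following an edge labelled by $e\in A_0$ above $q$ multiplies on the left by $q\cdot e$. Going horizontally around a unit square has an effect of the same kind. A closed lattice path in a convex set can be filled by unit squares within bounded distance of that set, and inside it if it is a box. Conversely, any element of $q\cdot A_0$ is obtained by travelling to $q$, using one edge, and retracing one's steps.
\end{proof}

In particular, a cell over $F$ has $|F|\,|A_F|<\infty$ points.

\paragraph{2.2. Components.} A primary decomposition gives an embedding $A\hookrightarrow\bigoplus_iM_i$, where $M_i$ is a quotient of $A$ with a single associated prime $P_i$, and the $P_i$ are the distinct associated primes of $A$. Let $K_i$ be the fraction field of $\Z[Q]/P_i$, $p_i$ its characteristic and $k_i$ its transcendence degree. The index $i$ is \emph{thick} if $k_i\ge2$.

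Let $Q_i\le Q$ consist of the elements whose image in $K_i$ is a root of unity, and write $|\cdot|_i=|\cdot|_{Q_i}$. It is a direct summand of $Q$. Since $P_i$ contains $p_i$ and acts nilpotently on $M_i$, a finite-index subgroup of $Q_i$ acts trivially on $M_i$. The module $A^{\le1}$ is the kernel of the map to the thick $M_i$, so
$$Z=\bigcap_{i\text{ thick}}Q_i.$$

\paragraph{2.3. Two estimates.} If a box $F$ has $n_a$ points along its $a$th side, set
$$N_i(F)=\max_T\prod_{a\in T}n_a,$$
where $T$ ranges over the sets of basis vectors that are algebraically independent in $K_i$.

\begin{lemma}\label{lem:size}
Let $F$ be a box, $J$ a set of indices, and $L=1+\operatorname{diam}F+\max_{j\in J}N_j(F)$. Given $u\in A_F$ and $x\in\pi^{-1}(F)$, there is $u'\in A_F$, with the same image as $u$ in $\bigoplus_{j\in J}M_j$, such that $x$ and $u'x$ are joined in their cell by a path of length $O(L)$. In particular, the image of $A_F$ in $\bigoplus_{j\in J}M_j$ has $e^{O(L)}$ elements.
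\end{lemma}

\begin{proof}
If $J$ is empty, take $u'=0$. Otherwise, let $T$ be a set of basis vectors that is algebraically dependent in every $K_j$, $j\in J$. Each such $P_j$ contains a polynomial in the variables $T$ with lexicographic leading coefficient $1$. A product of powers of these polynomials annihilates $\bigoplus_JM_j$ and still has leading coefficient $1$.

For $q\in F$, let $T(q)$ be the set of coordinates in which $q$ is further than a large constant from both ends of $F$. If $T(q)$ is dependent in every $K_j$, a translate of the above relation expresses the image of $q\cdot A_0$ in terms of lexicographically smaller points of $F$. So the image of $A_F$ is generated by the points $q$ for which $T(q)$ is independent in some $K_j$. These points lie in $O(1)$ sub-boxes, each with at most $\max_JN_j(F)$ points. They are therefore contained, together with $\pi(x)$, in a subtree of $F$ of size $O(L)$. Going around this tree gives the required path.
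\end{proof}

If $J$ contains all indices, then $u'=u$, and the lemma bounds the diameter of cells.

We say that an element of $M_i$ is \emph{$r$-located at $z\in Q$} if it lies in the image of $A_F$ for $F=\{q:|q-z|_i\le r\}$. Such elements form a subgroup. By Fact~\ref{fact:cell}, the image of $y-x$ is $(r+O(1))$-located at $z$ whenever $x,y$ are joined by a path projecting into this set $F$.

\begin{lemma}\label{lem:sep}
There is $C_0\ge1$ such that, if a non-zero element of $M_i$ is $r$-located at both $z$ and $z'$, with $r\ge1$, then $|z-z'|_i\le C_0r$.
\end{lemma}

\begin{proof}
We may assume $k_i\ge1$. Let $M(r)$ be the image of $A_{[-r,r]^d}$ in $M_i$. Since a finite-index subgroup of $Q_i$ acts trivially, our element lies in $z\cdot M(r')\cap z'\cdot M(r')$ for some integer $r'=O(r)$. After multiplying it by boundedly many generators of $P_i$, we may assume that it is a non-zero element of $M'=\{m\in M_i:P_im=0\}$.

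The Rees module $\bigoplus_rM(r)$ is finitely generated over the corresponding Rees ring of $\Z[Q]$, which is Noetherian. Hence so is $\bigoplus_r(M'\cap M(r))$. Thus every element of $M'\cap M(r)$ is a combination of a fixed finite subset of $M'$, with Laurent polynomials of degree $O(r)$ as coefficients. Moreover, $M'$ is torsion-free over $\Z[Q]/P_i$, so it embeds in a free module of finite rank. Taking a non-zero coordinate, we find that the image of $z-z'$ in $K_i$ is a quotient of two Laurent polynomials of degree $O(r)$.

Choose a normal projective model of $K_i$, and let $\deg\alpha$ be the degree of the polar divisor of $\alpha\in K_i^\times$. This function is subadditive under products and invariant under inversion, so $\deg(z-z')=O(r)$. On $Q$ it is the finite sum $\frac12\sum_D|\operatorname{ord}_D(q)|\deg D$, which vanishes exactly on $Q_i$. It is therefore comparable to $|\cdot|_i$.
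\end{proof}

\paragraph{2.4. Flips.} Choose $e_i\in A$ with annihilator $P_i$, and enlarge $A_0$ so that it contains $e_i$. Localising at $P_i$ shows that $\Z[Q]e_i$ embeds in $M_i$. Let $F$ be a box containing $0$, and let $T$ realise $N_i(F)$. The \emph{$i$-flips of $F$} are the elements $q\cdot e_i$, where $q\in F$ has zero coordinates outside $T$. There are $N_i(F)$ of them, and they are linearly independent over $\F_{p_i}$. Right multiplication of $x$ by a flip is realised by a path of length $O(1+\operatorname{diam}F)$ projecting into $\pi(x)+F$.

Given such a set $\mathcal E$ of flips, join $y$ to $ye$ for all $y\in\Gamma$ and $e\in\mathcal E$. We write $E^{+n}$ for the $n$-neighbourhood of $E\subset\Gamma$ in this graph.

\begin{lemma}\label{lem:expand}
If $E$ is finite and $|E^{+n}|<2^n|E|$, then $E^{+n}$ contains a set of at least $2^{|\mathcal E|/4}$ points that is connected by flips.
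\end{lemma}

\begin{proof}
Set $N=|\mathcal E|$. For some $j<n$ we have $|E^{+(j+1)}|<2|E^{+j}|$. So there are more than $N|E^{+(j+1)}|/2$ pairs $(y,e)$ with $y,ye\in E^{+(j+1)}$. Delete, one at a time, points that have remaining neighbours in fewer than $N/4$ directions. Each deletion destroys fewer than $N/2$ pairs, so something remains. A component of what remains is a subset of an affine space $\F_{p_i}^N$ in which every point has neighbours in at least $N/4$ coordinate directions. It has at least $2^{N/4}$ points: slice along a direction that is used, and apply induction to two non-empty slices.
\end{proof}

\paragraph{2.5. Conventions.} In Sections~\ref{s:clouds} and~\ref{s:height}, $f$ is a $(\lambda,\lambda)$-quasi-isometry of $\Gamma$, $\bar f$ is a quasi-inverse, and $\phi=\pi\circ f$. Statements are made for all $\lambda$, with constants depending on $\lambda$ but not on $f$, so they also apply to $\bar f$. The image of a path is made into a path by inserting geodesics.

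The parameter $\rho$ is always sufficiently large, and $X\lesssim Y$ means that $X\le(\log\rho)^CY$ for a constant $C$. We shall often combine the pigeonhole principle with the following consequence of \eqref{eq:basic}:
\begin{equation}\label{eq:pigeon}
\text{if }\pi(s)=\pi(s')\text{ and }s^{-1}t=s'^{-1}t',\text{ then }s'-s=t'-t.
\end{equation}

\section{Clouds of lamps}\label{s:clouds}

The proof of Theorem~\ref{thm:height} is an induction on the following property.

\begin{definition}
A direct summand $W\le Q$ is \emph{stable} if, for all $\lambda$ and $D$, there is $C$ such that the following holds for every $r\ge3$ and every path $\gamma$. If $\pi(\gamma)$ has diameter at most $r$ for $|\cdot|_W$ and at most $r^D$ for $|\cdot|$, then $\phi(\gamma)$ has diameter at most $r(\log r)^C$ for $|\cdot|_W$.
\end{definition}

Trivially, $Q$ is stable. Fix a stable subgroup $W$ and a basis of $Q$ extending a basis of $W$. Set $\eta=1/(d+1)$. Let $F_\rho$ be the box centred at $0$ with half-sides $\rho$ along $W$ and $\rho^\eta$ in the other directions. If $l_i$ is the transcendence degree of the subfield of $K_i$ generated by $W$, then
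$$N_i(F_\rho)\asymp\rho^{\nu_i},\qquad\text{where }\nu_i=l_i+\eta(k_i-l_i).$$
A \emph{$\rho$-cell} is a cell over a translate of $F_\rho$. It is \emph{centred at $x$} if it contains $x$ and lies over $\pi(x)+F_\rho$. We write $A_\rho(x)=A_{\pi(x)+F_\rho}$. By Lemma~\ref{lem:size}, $\phi$ takes only $\rho^{O(1)}$ values on a $\rho$-cell.

Our first lemma finds a cloud, in any prescribed component, near the image of any set that is not too small. This is where coarse surjectivity is used.

\begin{lemma}\label{lem:cloud}
Fix $i$ and $D$. Let $E\subset A_\rho(x)x$ satisfy $|E|\ge\rho^{-D}|A_\rho(x)|$. There is a subset $S$ of a fibre of $\pi$ such that:
\begin{itemize}
\item[(i)] $\rho^{\nu_i}\lesssim\log|S|$, and $s'-s$ has non-zero image in $M_i$ for all distinct $s,s'\in S$;
\item[(ii)] any two points of $S$ are joined by a path in the $\rho$-neighbourhood of $f(E)$;
\item[(iii)] $\bar f(S)$ lies in the $\rho$-cell centred at $x$.
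\end{itemize}
\end{lemma}

\begin{proof}
Let $F'$ be obtained from $F_\rho$ by dividing its half-sides by $(\log\rho)^{C_1}$, where $C_1\ge3$. We use the $i$-flips of $F'$ and set $n=\lceil(\log\rho)^2\rceil$. A point of $f(E)^{+n}$ is joined to some $f(y)$, $y\in E$, by a path of length $o(\rho)$ projecting into $\phi(y)+F'$. Apply stability to $\bar f$, with exponent $2/\eta$. If $C_1$ is large, the projection of the image of this path has $|\cdot|_W$-diameter $o(\rho^\eta)$. The image also has length $o(\rho)$ and starts near $y$, so it stays in the $\rho$-cell centred at $x$.

Since $f$ and $\bar f$ have fibres of bounded size, it follows that
$$|f(E)^{+n}|=O\big(|F_\rho|\,|A_\rho(x)|\big)\le\rho^{O(1)}|f(E)|<2^n|f(E)|.$$
The set given by Lemma~\ref{lem:expand} has the required properties.
\end{proof}

\begin{prop}\label{prop:osc}
Set $\nu=\max_j\nu_j$. If $\nu>1$ and $\nu_i=\nu$, then $\phi$ maps every $\rho$-cell to a set of $|\cdot|_i$-diameter $\lesssim\rho$.
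\end{prop}

\begin{proof}
Let $m_\rho(x)\in Q\otimes\R$ be the average of $\phi$ over $A_\rho(x)x$.

\begin{claim}\label{claim:pair}
There are $K,C_2\ge1$ such that $|m_\rho(ux)-m_\rho(x)|_i\le2K\rho$ whenever $u\in A$ satisfies $d(x,ux)\le L:=\rho^\nu(\log\rho)^{-C_2}$.
\end{claim}

Suppose that the inequality fails. By \eqref{eq:basic}, $|\phi(uy)-\phi(y)|=O(L)$ for every $y\in A_\rho(x)x$. So $|\phi(uy)-\phi(y)|_i>K\rho$ for a proportion at least $\rho^{-\nu}$ of these points. The pair $(\phi(y),\phi(uy))$ takes $\rho^{O(1)}$ values. It is therefore equal to a fixed pair $(z,z')$, with $|z-z'|_i>K\rho$, on a subset $E$ of proportion $\rho^{-O(1)}$. Let $S$ be given by Lemma~\ref{lem:cloud}, and set $\sigma(s)=f(u\bar f(s))$.

For $s\in S$, the point $\bar f(s)$ is within $O(\rho)$ of $A_\rho(x)x$, so $s^{-1}\sigma(s)$ has length $O(L+\rho)$. If $C_2$ is large, there are fewer than $|S|$ such elements. By \eqref{eq:pigeon}, we find distinct $s,s'\in S$ with $s'-s=\sigma(s')-\sigma(s)$. The path from $s$ to $s'$ given by Lemma~\ref{lem:cloud}(ii) projects within $O(\rho)$ of $z$, and its image under $\sigma$ projects within $O(\rho)$ of $z'$. Lemma~\ref{lem:sep} gives $|z-z'|_i=O(\rho)$, with a constant independent of $K$. This proves the claim.

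Now let $u\in A_{2\rho}(x)$. By Lemma~\ref{lem:size}, a path of length $O(\rho^\nu)$ joins $x$ to $ux$ in a $2\rho$-cell. Cut it into $\lesssim1$ pieces of length at most $L/2$, and move each cut point by $O(\rho)$ into the fibre of $x$. The claim gives $|m_\rho(ux)-m_\rho(x)|_i\lesssim\rho$. Averaging over $u$, we get
$$|m_{2\rho}(x)-m_\rho(x)|_i\lesssim\rho.$$
Sum this estimate over the scales $\rho/2,\rho/4,\dots$, down to a fixed scale. We obtain $|m_\rho(x)-\phi(x)|_i\lesssim\rho$ for every $x$. Finally, $m_\rho$ is constant on $A_\rho(x)x$, and the cell centred at $x$ lies within $O(\rho)$ of this orbit.
\end{proof}

\section{A height theorem}\label{s:height}

\subsection{Warm up}

Consider a cloud near a point $x$, and modify the lamps in a small region far from $x$. The modification may take too many steps for the counting argument of Claim~\ref{claim:pair}. But only the journey to the region and back has to be counted. Indeed, the modification commutes with the cloud. Up to the contributions of the journey, its effect on the image of the cloud is therefore located both near $\phi(x)$ and near the image of the region. By Lemma~\ref{lem:sep}, this effect vanishes.

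We need to know that these two locations are far apart in the relevant component. This is Lemma~\ref{lem:generic}. The argument itself is Lemma~\ref{lem:commute}.

\subsection{Moving past a cloud}

We keep the notation of Section~\ref{s:clouds}. Throughout this subsection, $I$ is a non-empty set of indices and $1<\nu'<\nu$ are real numbers such that:
\begin{itemize}
\item[(H1)] $\nu_i\ge\nu$ for $i\in I$, and $\nu_j<\nu'$ for $j\notin I$;
\item[(H2)] for every quasi-isometry and every $i\in I$, the map $\phi$ sends $\rho$-cells to sets of $|\cdot|_i$-diameter $\lesssim\rho$.
\end{itemize}
Set $\Delta(q)=\min_{i\in I}|q|_i$, and let $A'$ be the kernel of $A\to\bigoplus_{j\notin I}M_j$. Let $W^0$ be the subgroup of $W$ acting trivially on $\bigoplus_{i\in I}M_i$. It acts trivially on $A'$ and has finite index in $W\cap\bigcap_{i\in I}Q_i$.

\begin{lemma}\label{lem:generic}
There is $C$ such that, whenever $d(x,y)\le\rho^{\nu'}\log\rho$,
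$$\Delta(\phi(x)-\phi(y))\le C\Delta(\pi(x)-\pi(y))+\rho(\log\rho)^C.$$
\end{lemma}

\begin{proof}
Moving $y$ by $O(\Delta(\pi(x)-\pi(y))+1)$, we may assume that $\pi(x)-\pi(y)$ acts trivially on $M_i$ for some $i\in I$. Let $V$ be the span of the $i$-flips of $F_\rho$. For $v\in V$ we have $xv-x=yv-y$, hence $d(xv,yv)=d(x,y)$.

The pair $(\phi(xv),\phi(yv))$ equals a fixed pair $(z,z')$ on a subset $E\subset V$ of proportion $\rho^{-O(1)}$. By (H2), both $|z-\phi(x)|_j$ and $|z'-\phi(y)|_j$ are $\lesssim\rho$ for every $j\in I$. Lemma~\ref{lem:expand}, with $n=\lceil(\log\rho)^2\rceil$, gives a flip-connected set $S\subset E^{+n}\subset V$ with $\rho^\nu=O(\log|S|)$.

The images under $f$ of the flip paths connecting $xS$ project within distance $\lesssim\rho$ of $z$. The same holds for $yS$ and $z'$. By stability, the former images lie in a single cell, over a box whose sides are $\lesssim$ those of $F_\rho$. Lemma~\ref{lem:size} and (H1) show that this cell meets $e^{O(\rho^{\nu'})}$ orbits of $A'$.

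Sort the elements $v\in S$ according to the orbit $A'f(xv)$ and the element $f(xv)^{-1}f(yv)$. There are $e^{O(\rho^{\nu'}\log\rho)}$ classes, and $f$ has fibres of bounded size. By \eqref{eq:pigeon}, there are $v,v'\in S$ with
$$f(xv')-f(xv)=f(yv')-f(yv)\in A'\setminus\{0\}.$$
This element has non-zero image in some $M_j$ with $j\in I$. Lemma~\ref{lem:sep} yields $|z-z'|_j\lesssim\rho$, as required.
\end{proof}

\begin{lemma}\label{lem:commute}
There is $K\ge1$ with the following property. Let $r\ge\rho(\log\rho)^K$, $L\ge\rho$ and $z\in Q$. Let $\gamma_1,\dots,\gamma_m$ be paths such that $mL\le\rho^{\nu'}$ and:
\begin{itemize}
\item[(i)] each path starts within $L$ of the end of the previous one;
\item[(ii)] each vertex $y$ of these paths is within $L$ of $\pi^{-1}(z+W^0)$ and satisfies $\Delta(\pi(y)-z)\ge Kr$;
\item[(iii)] $\phi(u\gamma_j)$ has $|\cdot|_i$-diameter at most $r$, for all $u\in A$, $j\le m$ and $i\in I$.
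\end{itemize}
If $x,x'\in\pi^{-1}(z+W^0)$ are within $L$ of the start of $\gamma_1$ and of the end of $\gamma_m$ respectively, then $|\phi(x)-\phi(x')|_i\lesssim\rho$ for every $i\in I$.
\end{lemma}

Notice that the lengths of the paths are not restricted.

\begin{proof}
Fix $i\in I$. We first attach a cloud to $x$. Apply Lemma~\ref{lem:cloud} to $E=A_\rho(x)x$. For $s\in S$, the point $\bar f(s)$ is within $O(\rho)$ of $ux$ for some $u\in A_\rho(x)$. By Lemma~\ref{lem:size}, applied to the indices outside $I$, we can write $u=u'+b_s$ with $b_s\in A'\cap A_\rho(x)$ and $d(x,u'x)=O(\rho^{\nu'})$. Hence $s^{-1}f(b_sx)$ has length $O(\rho^{\nu'})$. Keeping its most frequent value and using \eqref{eq:pigeon}, we obtain a set
$$B\subset A'\cap A_\rho(x),\qquad\rho^\nu\lesssim\log|B|,$$
such that $f(b'x)-f(bx)$ is defined and has non-zero image in $M_i$ for all distinct $b,b'\in B$.

List the vertices of our paths in order as $y_0,\dots,y_T$, repeating one if necessary so that $T\ge1$. Choose $x_t\in\pi^{-1}(z+W^0)$ within $L$ of $y_t$, with $x_0=x$ and $x_T=x'$. Then $d(x_t,x_{t+1})\le3L$. Because $W^0$ fixes $B$ pointwise, we have $B\subset A_\rho(x_t)$ for every $t$. So (H2) provides $1\le\tilde\rho\lesssim\rho$ such that, for all $t$ and all $b,b'\in B$:
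\begin{itemize}
\item $|\phi(bx_t)-\phi(x_t)|_i\le\tilde\rho$;
\item when $f(b'x_t)-f(bx_t)$ is defined, its image in $M_i$ is $\tilde\rho$-located at $\phi(x_t)$.
\end{itemize}
We prove by induction on $t$ that $|\phi(x_t)-\phi(x)|_i\le C_0\tilde\rho$. Let $t\ge1$, and assume this for all earlier times.

Mark the times $0$, $t-1$, $t$, and all times up to $t$ at which a path starts or ends. Sort the elements $b\in B$ according to the values of $\phi(bx_s)$ and $f(bx_s)^{-1}f(by_s)$ for marked $s$, and of $f(bx_s)^{-1}f(bx_{s+1})$ for marked $s<t$. The number of classes is $\rho^{O(m)}e^{O(mL)}=e^{O(\rho^{\nu'})}$. So some class contains two distinct elements $b,b'$. For marked $s$, set
$$u_s=f(b'x_s)-f(bx_s)=f(b'y_s)-f(by_s).$$

\begin{claim}
If $s<s'$ are consecutive marked times, then $u_s$ and $u_{s'}$ have the same image in $M_i$.
\end{claim}

If $s'=s+1$, this follows from \eqref{eq:pigeon}. Otherwise $s'\le t-1$, and $y_s,y_{s'}$ belong to the same path $\gamma_j$. By the induction hypothesis, the image of $u_{s'}-u_s$ is $(C_0+1)\tilde\rho$-located at $\phi(x)$.

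Next, the image of $b\gamma_j$ joins $f(by_s)$ to $f(by_{s'})$. The image of $b'\gamma_j$, translated by $-u_s$, joins $f(by_s)$ to $(u_{s'}-u_s)f(by_{s'})$. By (iii), the image of $u_{s'}-u_s$ is therefore $(r+O(1))$-located at $\phi(by_s)$.

Finally, apply Lemma~\ref{lem:generic} to $\bar f$ and to the points $f(bx_s),f(by_s)$. Together with (ii), it gives
$$Kr\le C\,|\phi(bx_s)-\phi(by_s)|_i+\rho(\log\rho)^C,$$
where $C$ does not depend on $K$. We also have $|\phi(bx_s)-\phi(x)|_i\le(C_0+1)\tilde\rho$. For $K$ large, $r$ dominates both $(C_0+1)\tilde\rho$ and $\rho(\log\rho)^C$, and we get $|\phi(by_s)-\phi(x)|_i>2C_0r$. The claim now follows from Lemma~\ref{lem:sep}.

Consequently, $u_0$ and $u_t$ have the same non-zero image in $M_i$. It is $\tilde\rho$-located at $\phi(x)$ and at $\phi(x_t)$. Lemma~\ref{lem:sep} completes the induction.
\end{proof}

Every $i\in I$ is thick, so $Q_i\ne Q$. Hence some $v_0\in Q$ satisfies $\Delta(v_0)>0$. Taking multiples, we find for every $r\ge1$ a vector
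\begin{equation}\label{eq:v}
v\in Q\quad\text{with}\quad\Delta(v)\ge4Kr\quad\text{and}\quad|v|=O(r).
\end{equation}

\subsection{Proof of the height theorem}

\begin{prop}\label{prop:stable}
The subgroup $Z$ is stable.
\end{prop}

\begin{proof}
Since $Q$ is stable, it suffices to show that every stable $W\supsetneq Z$ contains a stable subgroup $W'\supset Z$ of smaller rank.

Some thick index $i$ satisfies $W\not\subset Q_i$. For this index $l_i\ge1$ and $k_i\ge2$, so $\nu:=\max_j\nu_j>1$. Set $I=\{i:\nu_i=\nu\}$ and $W'=W\cap\bigcap_{i\in I}Q_i$. Every $i\in I$ is thick, and has $l_i\ge1$ because $\eta d<1$. Hence $Z\subset W'\subsetneq W$. Choose the basis to be adapted to $W'\le W\le Q$; this does not change the $\nu_i$. Then (H1) holds for $\nu'$ close to $\nu$, and (H2) is Proposition~\ref{prop:osc}.

For $\alpha\ge1$ and $\eta\le\beta\le1$, consider the boxes with half-sides $\rho^\alpha$ along $W'$, $\rho$ along the rest of $W$, and $\rho^\beta$ in the other directions. Call $(\alpha,\beta)$ \emph{good} if $\phi$ maps the cells over these boxes to sets of $|\cdot|_i$-diameter $\lesssim\rho$ for all $i\in I$. By (H2), $(1,\eta)$ is good. Set $\theta=(\nu'-1)/(2d)$.

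\begin{claim}
If $(\alpha,\beta)$ is good, then so is $(\alpha+\theta,\min(1,\beta+\theta))$.
\end{claim}

Let $y,y'$ lie in a cell over a box $F$ of the larger shape. Cover $F$ by $O(\rho^{d\theta})$ overlapping sub-boxes $F_j$ of the smaller shape. There is a horizontal path from $y$ to a point $y''$ in the fibre of $y'$ that visits every $F_j$ and consists of $m=O(\rho^{d\theta})$ pieces, each projecting into some $F_j$. By Fact~\ref{fact:cell}, $y'-y''=\sum_ju_j$ with $u_j\in A_{F_j}$. During one visit to each $F_j$, insert a path over $F_j$ that multiplies on the left by $u_j$. We obtain a path from $y$ to $y'$, again made of $m$ such pieces.

Since $(\alpha,\beta)$ is good, these pieces satisfy condition (iii) of Lemma~\ref{lem:commute} for some $r$ with $\rho(\log\rho)^K\le r\lesssim\rho$. The box $F$ lies within $O(\rho)$ of $\pi(y)+W^0$. So conditions (i) and (ii) hold with $L=O(r)$ and $z=\pi(y)+v$, where $v$ is given by \eqref{eq:v}. Also $mL\lesssim\rho^{1+d\theta}$, hence $mL\le\rho^{\nu'}$. The lemma applies, and since $L\lesssim\rho$ it gives $|\phi(y)-\phi(y')|_i\lesssim\rho$. This proves the claim.

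By finitely many applications, $(D,1)$ is good for every $D\ge1$. Now let $\pi(\gamma)$ have $|\cdot|_{W'}$-diameter at most $r$ and diameter at most $r^D$. Taking $\rho$ to be a fixed multiple of $r$, we see that $\phi(\gamma)$ has $|\cdot|_i$-diameter $\lesssim r$ for $i\in I$. The same holds for $|\cdot|_W$, since $W$ is stable. The maximum of these seminorms is comparable to $|\cdot|_{W'}$. Bounded values of $r$ cause no difficulty because cells are finite. Thus $W'$ is stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
We may assume that $R$ is large and that some index is thick. We now use the previous subsection with $W=Q$, so that $F_\rho$ is a cube and $\nu_i=k_i$. Take for $I$ the set of all thick indices, with $\nu=2$ and $\nu'=3/2$. Then (H1) is clear, and (H2) follows from Proposition~\ref{prop:stable}. Set $\theta=1/(2d+4)$ and $\rho=R^{1-\theta}$.

First move $y$ horizontally by $O(|\pi(x)-\pi(y)|_Z+1)$ so that $\pi(x)-\pi(y)\in Z$. Then move it into the fibre of $x$ along a horizontal path that follows a segment parallel to $Z$. By stability, the second move changes $\phi$ by $\lesssim R^{1/2}$ for $|\cdot|_Z$. As $c<\theta$, it remains to prove that
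$$|\phi(ux)-\phi(x)|_Z\lesssim\rho\quad\text{for all }u\in A_F,$$
where $F$ is a cube of side $O(R)$ centred at $\pi(x)$.

Cover $F$ by $O(R^{d\theta})$ translates of $F_\rho$, called small cubes. Choose $r$ with $\rho(\log\rho)^K\le r\lesssim\rho$ bounding the diameters in (H2). With $v$ as in \eqref{eq:v}, set $z_a=\pi(x)+av$ for $0\le a\le|I|$. Let $q$ be the centre of a small cube. For each $i\in I$, at most one $a$ satisfies $|q-z_a|_i<2Kr$. So we can assign to each small cube an index $a$ such that $\Delta(q'-z_a)\ge Kr$ for all its points $q'$. Write $u=\sum_au_a$, where $u_a$ is a sum of elements supported on the small cubes assigned to $a$. It suffices to bound $|\phi(u_aw)-\phi(w)|_Z$ for each $a$ and each $w$ in the fibre of $x$.

Moving $w$ by $O(r)$, we may instead assume that $\pi(w)=z_a$. Write $u_a=v_1+\dots+v_m$, with one term for each small cube assigned to $a$. Choose $g_j$ of length $O(R)$ such that $wg_j$ lies over the $j$th cube. Let $\gamma_j$ be a path over this cube from $(v_1+\dots+v_{j-1})wg_j$ to $(v_1+\dots+v_j)wg_j$. These paths satisfy (i)--(iii) of Lemma~\ref{lem:commute} with $z=z_a$ and $L=O(R)$. Moreover, $mL\le\rho^{3/2}$ because $1+d\theta<\frac32(1-\theta)$. Hence $|\phi(u_aw)-\phi(w)|_i\lesssim\rho$ for every thick $i$. The maximum of these seminorms is comparable to $|\cdot|_Z$, which concludes the proof.
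\end{proof}

\section{The rigidity theorem}\label{s:rigid}

From now on $\Gamma$ is thick, and $\psi:\Lambda\to\Gamma$ is a quasi-isometry from a finitely generated group, with quasi-inverse $\bar\psi$. In particular $\Lambda$ is amenable.

\subsection{The height cocycle}

Set $h=\pi\circ\psi$ and
$$\ell(k)=\sup_{g\in\Lambda}|h(gk)-h(g)|\qquad(k\in\Lambda).$$
This function is symmetric and subadditive, and $\ell(k)=O(|k|)$. The \emph{width} of a path in $\Lambda$ is the maximum of $\ell(a^{-1}a')$ over its vertices $a,a'$. The maps $\psi\circ g\circ\bar\psi$, $g\in\Lambda$, are quasi-isometries with uniform constants. So Theorem~\ref{thm:height} gives a constant $C$ such that, if $1$ and $k$ are joined by a path of width at most $R$, with $R\ge1$, then
\begin{equation}\label{eq:width}
\ell(k)\le C\left(|h(gk)-h(g)|+R^{1-c}\right)\quad\text{for every }g\in\Lambda.
\end{equation}
Indeed, translate the path by $g$, push it to $\Gamma$, and apply the theorem to $\psi\circ g'g^{-1}\circ\bar\psi$ for each $g'\in\Lambda$.

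A right-invariant mean on $\Lambda$ defines a semi-inner product on $\ell^\infty(\Lambda,Q\otimes\R)$. Let $\mathcal H$ be the associated real Hilbert space, on which $\Lambda$ acts by $(k\xi)(g)=\xi(gk)$. The formula $b(k)(g)=h(gk)-h(g)$ defines a cocycle $b:\Lambda\to\mathcal H$. In the situation of \eqref{eq:width},
\begin{equation}\label{eq:compare}
\|b(k)\|\le\ell(k)\le C\left(\|b(k)\|+R^{1-c}\right).
\end{equation}
Apply this to the pairs of vertices of a path $\gamma$ starting at $1$. It shows that the width of $\gamma$ is $O(1+\max_{k\in\gamma}\|b(k)\|)$.

For a closed invariant subspace $V\subset\mathcal H$, let $b_V$ denote the orthogonal projection of $b$ onto $V$.

\begin{lemma}\label{lem:finite}
For every $\varepsilon>0$, there is a finite-dimensional invariant subspace $V\subset\mathcal H$ such that $\|b(k)-b_V(k)\|\le\varepsilon|k|+O(1)$ for all $k\in\Lambda$.
\end{lemma}

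\begin{proof}
Let $U$ be the orthogonal complement of the sum of all finite-dimensional invariant subspaces. It suffices to show that $b_U$ is a pointwise limit of coboundaries. For then $\|b_U(k)\|=o(|k|)$, and $V$ can be chosen so that $b-b_U-b_V$ is small on the generators.

Let $(X_n)$ be the simple random walk on $\Lambda$, and $(X'_n)$ an independent copy. Recall that every cocycle is the sum of a limit of coboundaries and a \emph{harmonic} cocycle, i.e.\ one whose values on the generators sum to zero. Moreover, every cocycle $b'$ satisfies $\E\|b'(X_n)\|^2\le n\,\E\|b'(X_1)\|^2$; see \cite{Oza,EO}. In particular, $\E\|b'(X_n)\|^2=o(n)$ if $b'$ is a limit of coboundaries.

Let $\beta$ be the harmonic part of $b_U$, and suppose that $\tau^2:=\E\|\beta(X_1)\|^2>0$. Then $\beta(X_n)$ is a martingale with bounded increments. Its second moment is $\tau^2n$ and its fourth moment is $O(n^2)$. So $\|\beta(X_n)\|\ge\tau\sqrt n/2$ with probability at least some $\kappa>0$. Also,
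$$\E[\beta(X_n)\otimes\beta(X_n)]=\sum_{j<n}P^j\,\E[\beta(X_1)\otimes\beta(X_1)],$$
where $P$ is the averaging operator on $U\otimes U$. This space has no non-zero invariant vector, so the right-hand side has norm $o(n)$ by the mean ergodic theorem. In other words,
\begin{equation}\label{eq:orth}
\E\,\langle\beta(X_n),\beta(X'_n)\rangle^2=o(n^2).
\end{equation}

On the other hand, a decomposition into dyadic time intervals gives
$$\E\max_{j\le n}\|b(X_j)\|=O(\sqrt n\log n).$$
So, with probability tending to one, the path $X_0,\dots,X_n$ has width at most $R=\sqrt n(\log n)^2$. Notice that $R^{1-c}=o(\sqrt n)$. By \eqref{eq:compare} and Markov's inequality, there is $C'$ such that, for every $\delta>0$ and all large $n$, the following hold together with this width bound, with probability at least $\kappa/2$:
$$|h(X_n)-h(1)|\le C'\sqrt n,\qquad\|\beta(X_n)\|\ge\tfrac12\tau\sqrt n,\qquad\|b_U(X_n)-\beta(X_n)\|\le\delta\sqrt n.$$
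A Euclidean ball of radius $C'\sqrt n$ is covered by boundedly many sets of diameter $\delta\sqrt n$. Hence, with probability bounded below independently of $n$, both walks satisfy all these conditions and $|h(X_n)-h(X'_n)|\le\delta\sqrt n$. In this event, \eqref{eq:width} with $g=X_n$ gives
$$\|b(X_n)-b(X'_n)\|\le\ell(X_n^{-1}X'_n)\le C\delta\sqrt n+o(\sqrt n).$$
So $\|\beta(X_n)-\beta(X'_n)\|\le(C+3)\delta\sqrt n$. For $\delta$ small, this forces $\langle\beta(X_n),\beta(X'_n)\rangle\ge\tau^2n/8$, contradicting \eqref{eq:orth}.
\end{proof}

\subsection{Proofs of the rigidity statements}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Take $V$ as in Lemma~\ref{lem:finite}, for a small $\varepsilon$ specified below. The cocycle $b_V$ defines a homomorphism $\Theta:\Lambda\to\operatorname{Isom}(V)$. Its image is finitely generated, linear and amenable, so it is virtually solvable by the Tits alternative \cite{Tits}. A virtually solvable subgroup of an orthogonal group is virtually abelian. Hence $\Theta(\Lambda)$ is virtually metabelian.

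It remains to show that every finitely generated subgroup $H\le\ker\Theta$ is finite. Join $1$ to the generators of $H$ by geodesics, and let $Y$ be the union of their $H$-translates. This is a connected subgraph on which $b_V$ is bounded. We claim that $\ell$ is bounded on $Y$.

Suppose not. Given a large $R$, follow a path in $Y$ from $1$ to its first vertex $k$ with $\ell(k)\ge R$. This path has width $O(R)$, and $|h(k)-h(1)|\le R+O(1)$. Pulling back a horizontal geodesic starting at $\psi(1)$, we find $k'\in\Lambda$ with $|k'|\le C_3R$ and $|h(k')-h(k)|=O(1)$. Here $C_3$ depends only on $\psi$. The path from $k'$ to $1$ and then to $k$ has width $O(R)$, so \eqref{eq:width} gives $\ell(k'^{-1}k)=o(R)$. Thus $\|b(k)-b(k')\|=o(R)$, and in particular $\|b_V(k')\|=o(R)$. By the choice of $V$,
$$\|b(k)\|\le\|b(k')\|+o(R)\le\varepsilon C_3R+o(R).$$
Now \eqref{eq:compare} yields $R\le\varepsilon CC_3R+o(R)$. This is impossible if $\varepsilon<1/(CC_3)$, a condition that does not depend on $H$.

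So $h$ is bounded on $Y$. Since $Y$ is connected, $\psi(Y)$ lies in a single cell, which is finite. Therefore $H$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
In case (iii), let $q\in Z$. Every associated prime of $A$ contains a minimal one, which has dimension zero or at least two. Modulo the latter, $q$ is a root of unity. So $q$ lies in every $Q_i$, and a non-zero multiple of it acts trivially on $A$. Hence $q=0$, and the group is thick.

In case (i), replacing each $F_j$ by a cyclic group of the same order does not change the Cayley graph, and gives a group of type (iii). In case (ii), pass to a finite-index subgroup whose group $Q$ of linear parts is torsion-free and which contains all the translations. These form a non-zero torsion-free module over the subring of $K$ generated by $Q$, a domain of dimension at least two. This is again of type (iii).
\end{proof}

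\section{Open questions}

\paragraph{Bounded error.} Our clouds must be large compared with the cost of travelling between them and the other lamps. This is the source of the error term in Theorem~\ref{thm:height}. For lamplighters over $\Z^d$ with $d\ge2$, the error is bounded \cite{GT}.

\begin{question}
Does every quasi-isometry of a thick group map each coset of $A$ within bounded distance of a coset of $A$?
\end{question}

\paragraph{The remaining metabelian groups.} A curve component has only $e^{O(\rho)}$ configurations in a region of size $\rho$, so it carries no cloud. In characteristic zero, cells are infinite.

\begin{question}
Can clouds be combined with the methods of \cite{EFW,OAI} to answer Question~\ref{q:main} for all finitely generated metabelian groups?
\end{question}

\end{document}
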